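\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Failure of hypoellipticity for Boltzmann and Landau equations]
{The failure of hypoellipticity for the inhomogeneous Boltzmann and Landau equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that weak solutions of the spatially inhomogeneous Boltzmann
equation without angular cutoff, and of the Landau equation, need not
become smooth. For hard potentials we construct solutions on $\T^n$
with finite mass, energy and entropy, with Gaussian tails and without
vacuum, which stay unbounded for a whole interval of time along a
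prescribed closed set of box dimension less than $n-1$.
\end{abstract}

\maketitle

\section{Introduction}\label{sect1}

The spatially homogeneous Boltzmann equation without angular cutoff
regularizes like a heat equation. For hard potentials, its weak
solutions with finite mass, energy and entropy are $C^\infty$ at all
positive times \cite{DW,CH,AMUXY2}, and the same holds for the Landau
equation \cite{DV}.

Much of the work on kinetic hypoellipticity was driven by the question
whether weak solutions of the \emph{inhomogeneous} equations become
smooth too. With these equations in view, Chen, Li and Xu \cite{CLX}
proved interior Gevrey regularity for linear and semilinear
Fokker--Planck equations whose velocity diffusion is bounded below.
For the Boltzmann and Landau equations themselves, smoothing is known
for solutions which already have some regularity or are close to
equilibrium in a strong norm, in $C^\infty$ \cite{AMUXY1} and in
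Gevrey or analytic classes \cite{CaoLX,JCLX,HJL}. Imbert and Silvestre
\cite{IS} obtained $C^\infty$ estimates assuming that the mass, energy
and entropy densities are bounded and that the mass density is bounded
below; see \cite{GIMV,HS,Sn} for the Landau equation. For general weak
solutions one has strong compactness \cite{AV} and a small gain of
Sobolev regularity after renormalization \cite{AM}. Away from vacuum,
the only obstruction to smoothing known to us comes from slowly
decaying velocity tails, for very soft potentials \cite{HJ}.

In this paper we answer the question in the negative for hard
potentials. We consider
\begin{equation}\label{eq}
X_0f:=\partial_tf+v\cdot\partial_xf=Q(f,f),\qquad
x\in\T^n,\quad v\in\R^n,\quad n\geq2 .
\end{equation}
Throughout, $0<\gamma\leq1$ and $z=v-v_*$. The operator $Q$ is either
the Boltzmann operator
\[
Q(g,f)=\int_{\R^n}\int_{\mathbb S^{n-1}}|z|^\gamma b(\cos\theta)
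\,(g'_*f'-g_*f)\,d\sigma\,dv_*,
\]
or the Landau operator
\[
Q(g,f)=\nabla_v\cdot\int_{\R^n}|z|^{\gamma+2}\,\Pi(z)
\big(g_*\nabla f-f\,(\nabla g)_*\big)\,dv_* .
\]
Here $v',v'_*=\frac12(v+v_*\pm|z|\sigma)$ and
$\cos\theta=\sigma\cdot z/|z|$, and $\Pi(z)$ is the orthogonal
projection on $z^\perp$. As usual $b$ is symmetrized, so that it is
supported in $0<\theta\leq\pi/2$, and on this interval
\[
\sin^{n-2}\theta\;b(\cos\theta)\approx\theta^{-1-2s},\qquad 0<s<1 .
\]

Let us fix the notion of solution. In both cases
$\int Q(g,f)\varphi\,dv=\iint g_*f\,A\varphi\,dv\,dv_*$, with
respectively
\[
A\varphi=|z|^\gamma\!\int b\,(\varphi'-\varphi)\,d\sigma,\qquad
A\varphi=|z|^{\gamma+2}\,\Pi:\nabla^2\varphi
-2(n-1)|z|^\gamma z\cdot\nabla\varphi .
\]
In the first formula the azimuthal integration is done first. A
\emph{weak solution} on $[0,T]$ is a function $f\geq0$, weakly
continuous in time with values in $L^1$, such that
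$\iint f(1+|v|^2+|\log f|)\,dx\,dv$ is bounded and
\begin{equation}\label{weak}
\Big[\iint f\varphi\,dx\,dv\Big]_0^t
=\int_0^t\!\!\iint f\,X_0\varphi\,dx\,dv\,dt'
+\int_0^t\!\!\iiint ff_*\,A\varphi\,dx\,dv\,dv_*\,dt'
\end{equation}
for all $t\leq T$ and all
$\varphi\in C_0^\infty([0,T]\times\T^n\times\R^n)$. We require the
last integral to converge absolutely, so no renormalization is
involved.

Let $r:\T^n\to[0,1]$ be a Lipschitz function and let $a>1$. Put
\begin{equation}\label{data}
S=\{r=0\},\qquad \rho=r^{-a},\qquad w=r^{a/\gamma},\qquad
M(x,v)=\rho\,w^{-n}e^{-|v|^2/w^2}.
\end{equation}
The local Maxwellian $M$ becomes infinitely dense and infinitely cold
on $S$. We write $\jb v=(1+|v|^2)^{1/2}$.

\begin{thm}\label{th1}
Let $Q$ be the Boltzmann operator, with any $0<s<1$, or the Landau
operator. Suppose that $\rho\log\rho\in L^1(\T^n)$, and let
$\Lambda\geq1$, $q\geq n+5$. There are $T,\beta,C>0$, depending only
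on $Q,a,\Lambda,q$ and the Lipschitz constant of $r$, with the
following property. For every measurable $f_0$ with
$\Lambda^{-1}M\leq f_0\leq\Lambda M$, equation \eqref{eq} has a weak
solution on $[0,T]$ with datum $f_0$ such that, for every $t\in[0,T]$
and almost every $(x,v)$,
\begin{equation}\label{main}
C^{-1}\rho\,w^{-n}\,\mathbf 1_{\{|v|\leq w/2\}}\leq f(t,x,v)\leq
C\rho\,w^{-n}\jb{v/w}^{-q}e^{-\beta|v|^2}.
\end{equation}
In particular, for every $t\in[0,T]$, the function $f(t)$ is
essentially unbounded near every point of $S\times\{0\}$.

This solution satisfies the local conservation laws of mass, momentum
and energy, and the entropy inequality
$\iint f(t)\log f(t)\leq\iint f_0\log f_0$. In the Boltzmann case the
time integral of the entropy dissipation may be added to the left side.
\end{thm}

\noindent{\bf Remark.} Every nonempty closed set $S$ of upper box
dimension $d<n-1$ can occur: take $r\approx{\rm dist}(\cdot,S)$ and
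$1<a<n-d$. In dimension three this includes points and smooth curves.
For $r=\min(1,|x|/\delta)$ and $a<n$, the datum $M$ equals the global
Maxwellian $e^{-|v|^2}$ for $|x|\geq\delta$, and its relative entropy
is $O(\delta^n)$. The rescaled solutions
$\lambda^{1-n-\gamma}f(\lambda t,x,v/\lambda)$ stay singular up to time
$T/\lambda$.

\medskip
\noindent{\bf Remark.} By \eqref{main},
\[
\int f\,dv\approx\rho\geq1,\qquad \int f|v|^2dv\leq C,\qquad
f\leq Ce^{-\beta|v|^2}\quad\text{for }|v|\geq1 .
\]
So the singularity is due neither to vacuum, nor to concentration of
energy, nor to large velocities. Given $p<n$, take for $S$ a point and
$a$ close to $1$. The mass and entropy densities then belong to
$L^\infty_tL^p_x$. Thus no smoothing theorem holds if the pointwise
upper bounds on these two quantities in \cite{IS} are relaxed to $L^p$
bounds with $p<n$. The exponent $n$ is critical for the scaling
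$f\mapsto\lambda f(\lambda t,\lambda x,v)$. The Maxwellian lower bound
of \cite{IMS2} fails as well, since $f\to0$ as $x\to S$ for $v\neq0$.

\medskip
Our second result locates the singularity exactly. It covers all hard
inverse power laws in dimension three, for which $\gamma=1-4s$.

\begin{thm}\label{th2}
In Theorem \ref{th1}, let $Q$ be the Boltzmann operator with
$0<s<1/2$, and let $f_0=M$. Suppose that $r$ is smooth outside $S$,
with $|\partial^\alpha r|\leq C_\alpha r^{1-|\alpha|}$ for all
$\alpha$. Given $N\geq2$, the constants and the solution can be chosen
so that the derivatives $\partial^\alpha_{x,v}f$, $|\alpha|\leq N$, are
bounded outside every neighborhood of $S\times\{0\}$, uniformly on
$[0,T]$. For $x\notin S$ the solution is $C^1$ and satisfies
\eqref{eq} pointwise.
\end{thm}

\noindent{\bf Remark.} A small multiple of Whitney's regularized
distance to $S$ satisfies the hypothesis on $r$. Both theorems concern
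the persistence of a singularity, and say nothing about blow-up from
smooth data. We do not claim uniqueness among all weak solutions, and
we leave open the cases $\gamma\leq0$ and $a\leq1$.

\medskip
The mechanism has two parts. First, the gas near $S$ evolves slowly:
its collision frequency is $\rho w^\gamma=1$, and a thermal particle
needs the time $r/w\geq1$ to travel the distance $r$. This uses
$\gamma>0$. Second, this gas is opaque: since $a>1$, the integral of
$\rho$ diverges along every segment ending on $S$. The warmer
particles, which would supply a velocity diffusion bounded below, are
stopped before they arrive.

We turn this picture into a pair of barriers. The comparison principle
for $Q(g,\cdot)$ is that of Gamba, Panferov and Villani \cite{GPV}, and
the monotone iteration goes back to Kaniel and Shinbrot \cite{KS}. The
fact that a steep polynomial barrier produces a damping of order
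$|v|^\gamma$ without cutoff is due to Imbert, Mouhot and Silvestre
\cite{IMS1}. Compactly supported lower barriers were used in
\cite{HST}. The new point is a barrier which degenerates on $S$ in such
a way that the damping $\rho|v|^\gamma$ absorbs the transport term.

Section \ref{sect2} contains pointwise estimates for the collision
operator which are uniform in the deviation angle. In Section
\ref{sect3} we build the barriers and prove the two theorems.

\section{Pointwise estimates}\label{sect2}

We begin by writing both operators as superpositions of collisions with
a fixed angle. Let $\E$ denote the average over unit vectors $\omega$
orthogonal to the relative velocity. For $\tau=\tan(\theta/2)\in(0,1]$
put
\[
v'=v+\frac{\tau|z|\omega-\tau^2z}{1+\tau^2},\qquad
A_\tau\varphi=\tau^{-2}|z|^\gamma\big(\E\varphi(v')-\varphi(v)\big).
\]
We have $\E\omega=0$ and $\E\,\omega\otimes\omega=\Pi/(n-1)$. Hence
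Taylor's formula gives
\begin{equation}\label{Abound}
|A_\tau\varphi|\leq\|\nabla\varphi\|_\infty|z|^{1+\gamma}
+\|\nabla^2\varphi\|_\infty|z|^{2+\gamma}.
\end{equation}
It also shows that $A_\tau\varphi$ extends continuously to $\tau=0$,
and that $2(n-1)A_0$ is the operator $A$ of the Landau equation. So in
both cases
\[
A=\int_{[0,1]}A_\tau\,\mu(d\tau)
\]
with a finite measure $\mu\neq0$. For the Boltzmann operator
$\mu(d\tau)\approx\tau^{1-2s}d\tau$, and for the Landau operator $\mu$
is a point mass at $0$.

For $\tau>0$, the bilinear operator with weak form $A_\tau$ is
\begin{equation}\label{Qtau}
Q_\tau(g,F)(v)=\tau^{-2}\int g(u)\,|v-u|^\gamma
\big[J_\tau\,\E F(v+\xi\omega)-F(v)\big]\,du,
\end{equation}
where
\[
\xi=\tau|v-u|,\qquad \omega\perp v-u,\qquad
J_\tau=(1+\tau^2)^{(n+\gamma)/2}.
\]
This is the change of variables of \cite{ADVW}. To check it, use polar
coordinates centered at $u=v_*$. We have
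$|v-u|=(1+\tau^2)^{1/2}|v'-u|$, which produces the factor $J_\tau$. The
directions of $v-u$ and $v'-u$ form a uniformly distributed pair of
unit vectors at angle $\theta/2$, and the law of this pair is
symmetric. Thus $v=v'+\tau|v'-u|\omega'$, with $\omega'$ uniformly
distributed among the unit vectors orthogonal to $v'-u$.

We shall test \eqref{Qtau} on the functions
\begin{equation}\label{Psi}
\Psi(v)=P(v)e^{-\beta|v|^2},\qquad
P(v)=\Big(1+\frac{|v|^2}{2k}\Big)^{-k}\big(1+\eta|v|^2\big)^{-l},
\end{equation}
where $k\geq n+3$, $l\geq0$, $0\leq\eta\leq1$ and $0\leq\beta\leq1/4$.
They are nonincreasing in $|v|$ and in each of the four parameters. In
this section $C$ may depend on $n,k,l,\Lambda$, but never on
$\tau,\eta,\beta$.

\begin{prp}\label{prp1}
For every $\Lambda\geq1$ there is $k_*=k_*(n,\Lambda)\geq n+3$ with the
following property. For $k\geq k_*$ and $l\geq0$ there are
$\beta_*\in(0,1/4]$ and $C$ such that, if $\beta\leq\beta_*$ and
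\[
0\leq g\leq\Lambda\Psi,\qquad \int_{|u|\leq1}g\,du\geq\Lambda^{-1},
\]
then for all $v\in\R^n$ and $0<\tau\leq1$,
\[
Q_\tau(g,\Psi)\leq\Big(C-\frac{|v|^\gamma}{16\Lambda}\Big)\Psi .
\]
\end{prp}

The proof rests on three lemmas. They treat, in turn, slow collision
partners, fast partners, and the collisions in which a slow particle is
accelerated to the velocity $v$. In these lemmas $R=|v|$ satisfies
$R^2\geq22k$, so that $R\geq8$, and we write
\[
I=J_\tau\,\E\Psi(v+\xi\omega)-\Psi(v),\qquad
\Psi^\flat=\Psi\,\mathbf 1_{\{|\cdot|<R/8\}} .
\]
Since $\omega\cdot v=\omega\cdot u$, we have for $y\geq0$
\begin{equation}\label{energy}
|v+y\omega|^2=R^2+y^2+2y\,\omega\cdot u\geq R^2-|u|^2+(y-|u|)^2 .
\end{equation}

\begin{lem}\label{slow}
Let $m=\min\{1,\tau^2(1+\beta R^2)\}$ and $\lambda=\beta+R^{-2}$. If
$|u|\leq R/8$, then
\[
I\leq m\,\Psi(v)\Big(-\frac14+C\lambda\jb u^4e^{\beta|u|^2}\Big).
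\]
\end{lem}

\begin{proof}
Write $\Psi(v)=\psi(|v|^2)$. We have
$\frac78\tau R\leq\xi\leq\frac98\tau R$, and hence
$\xi^2\geq\frac12\tau^2(2k+R^2)$. Since $k\geq n+3$,
\[
J_\tau(1+\tau^2/2)^{-k}\leq J_\tau(1+\tau^2)^{-k/2}
\leq(1+\tau^2)^{-1}\leq e^{-\tau^2/2}.
\]
Therefore
\begin{equation}\label{good}
J_\tau\psi(R^2+\xi^2)\leq e^{-\tau^2(1+\beta R^2)/2}\,\Psi(v)
\leq(1-m/4)\Psi(v).
\end{equation}

It remains to compare $\E\Psi(v+\xi\omega)$ with $\psi(R^2+\xi^2)$. Put
\[
E_0=R^2-|u|^2+(\xi-|u|)^2\geq R^2/2 .
\]
For $E\geq E_0$ we have
\[
\psi''(E)\leq C\lambda^2\psi(E)\leq C\lambda^2\psi(E_0)
\leq C\lambda^2\,\Psi(v)\,e^{\beta|u|^2}e^{-\beta(\xi-|u|)^2}.
\]
By \eqref{energy}, Taylor's formula and $\E\omega=0$,
\[
\E\Psi(v+\xi\omega)-\psi(R^2+\xi^2)\leq
C\lambda|u|^2e^{\beta|u|^2}\Psi(v)\cdot
\lambda\xi^2e^{-\beta(\xi-|u|)^2}.
\]
The last factor is at most $2\tau^2(1+\beta R^2)$. It is also at most
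$4\jb u^2$, because
$\lambda\xi^2\leq2+2\beta|u|^2+2\beta(\xi-|u|)^2$. So it is at most
$4m\jb u^2$. Together with \eqref{good}, this proves the lemma.
\end{proof}

\begin{lem}\label{fast}
If $|u|\geq R/8$, then
\[
I\leq J_\tau\,\E\Psi^\flat(v+\xi\omega)
+C\tau^2|u|^4e^{\beta|u|^2}\Psi(v).
\]
\end{lem}

\begin{proof}
Here $|u|\geq1$ and $\xi\leq9\tau|u|$. If $y\geq0$ and
$|v+y\omega|\geq R/8$, then $P(v+y\omega)\leq CP(v)$, and
\eqref{energy} gives
\begin{equation}\label{compare}
\Psi(v+y\omega)\leq Ce^{\beta|u|^2}\Psi(v).
\end{equation}
If $\xi>R/2$, then $1\leq\xi^2\leq81\tau^2|u|^2$, and the claim follows
from \eqref{compare}. If $\xi\leq R/2$, we use Taylor's formula, the
bound $|\nabla^2\Psi|\leq C\jb{\cdot}^2\Psi$ and \eqref{compare}. As
$J_\tau-1\leq C\tau^2$, we get
\[
I\leq C(\tau^2+\xi^2R^2)e^{\beta|u|^2}\Psi(v)
\leq C\tau^2|u|^4e^{\beta|u|^2}\Psi(v).\qedhere
\]
\end{proof}

\begin{lem}\label{exchange}
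There is $C_n$, depending only on $n$, such that with
$\vartheta_k=C_n(2/3)^k$,
\[
\tau^{-2}J_\tau\int\Psi(u)\,|v-u|^\gamma\,\E\Psi^\flat(v+\xi\omega)\,du
\leq\vartheta_kR^\gamma\Psi(v).
\]
\end{lem}

\begin{proof}
Let $z=v-u$ and $h=\tau|z|\omega$. The pair $(z/|z|,\omega)$ is
uniformly distributed among orthonormal pairs. So we may use $h$ and
$z/|z|\perp h$ as variables, and $du\,\E$ becomes $\tau^{-n}dh\,\E$.

Suppose that $|v+h|<R/8$. Then $\frac78R\leq\tau|z|\leq\frac98R$ and
$z\cdot v=z\cdot(v+h)\leq|z|R/8$. Since $R^2\geq22k$, it follows that
\[
|u|^2\geq R^2+|z|\Big(|z|-\frac R4\Big)
\geq R^2+\frac{35R^2}{64\tau^2}\geq R^2+\frac{2k+R^2}{2\tau^2}.
\]
Consequently
\[
\Psi(u)\leq\Big(1+\frac1{2\tau^2}\Big)^{-k}\Psi(v)
\leq3^{(n+3)/2}\,\tau^{n+3}\,(2/3)^k\,\Psi(v).
\]
To conclude, use $|z|^\gamma\leq2R^\gamma/\tau$,
$J_\tau\leq2^{(n+1)/2}$ and
$\int\Psi\leq\int(1+|v|^2/2n)^{-n}dv$.
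\end{proof}

\begin{proof}[Proof of Proposition \ref{prp1}]
Choose $k_*\geq n+3$ with $\vartheta_{k_*}\leq1/(16\Lambda^2)$. Let
$R=|v|\geq R_0$, where $R_0^2\geq22k$. Note that
$g(u)e^{\beta|u|^2}\leq\Lambda P(u)$ and $\int P(u)\jb u^5du\leq C$. If
$\beta_*$ and $1/R_0$ are small enough, Lemma \ref{slow} and the
inequality $m\geq\tau^2$ give
\[
\int_{|u|\leq R/8}g\,|v-u|^\gamma I\,du
\leq mR^\gamma\Psi(v)\Big(-\frac7{32\Lambda}+C\lambda\Big)
\leq-\frac{\tau^2R^\gamma}{8\Lambda}\Psi(v).
\]
Lemmas \ref{fast} and \ref{exchange} give
\[
\int_{|u|\geq R/8}g\,|v-u|^\gamma I\,du
\leq\tau^2\big(C+\Lambda\vartheta_kR^\gamma\big)\Psi(v).
\]
The sum of these two bounds is the assertion for $|v|\geq R_0$. For
$|v|\leq R_0$ we have $\Psi(v)\geq1/C$, and Taylor's formula gives
$|I|\leq C\tau^2\jb u^2$. So the assertion holds there after enlarging
$C$.
\end{proof}

To estimate differences and derivatives of solutions we need a bound in
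which the first argument has no sign.

\begin{prp}\label{prp2}
Let $\Psi$ be as in \eqref{Psi} with $\beta=0$, and let $0\leq\nu<1$.
Suppose that
\[
|h|\leq\Psi,\qquad |F|\leq B_0\Psi,\qquad
\jb v^{2/(1-\nu)}|F|\leq B_1\Psi .
\]
If $\nu>0$, suppose also that $|\nabla F|\leq B_1\Psi$. Then
\[
|Q_\tau(h,F)|\leq\big(CB_1\tau^{\nu-2}+\vartheta_kB_0|v|^\gamma\big)\Psi,
\]
where $C$ may also depend on $\nu$.
\end{prp}

\begin{proof}
Let $R=|v|$ and suppose first that $R^2\geq22k$. We claim that
\begin{equation}\label{incr}
|F(v+\xi\omega)-F(v)|\leq B_0\Psi^\flat(v+\xi\omega)
+CB_1\xi^\nu R^{-2}\Psi(v).
\end{equation}
Outside the ball of radius $R/8$ we have
$|F|\leq CB_1R^{-2/(1-\nu)}\Psi(v)$. This gives \eqref{incr} if $\nu=0$
or $\xi>R/2$. In the remaining case the left side is bounded both by
$CB_1R^{-2/(1-\nu)}\Psi(v)$ and by $CB_1\xi\Psi(v)$, and we take the
geometric mean with exponents $1-\nu$ and $\nu$.

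Now insert \eqref{incr} and
$(J_\tau-1)|F(v)|\leq CB_1\tau^2R^{-2}\Psi(v)$ in \eqref{Qtau}. The
term with $\Psi^\flat$ is bounded by Lemma \ref{exchange}. For the
others use $\int\Psi(u)\jb{v-u}^2du\leq CR^2$. For $R^2\leq22k$ it
suffices to note that $|F|\leq B_1$ and
$|F(v+\xi\omega)-F(v)|\leq2B_1\xi^\nu$.
\end{proof}

\section{Singular solutions of the nonlinear equations}\label{sect3}

We first introduce approximate problems. Multiplying $f$ by a constant
and enlarging $\Lambda$, we may assume that $\mu$ has total mass one.
Let $0<\eps\leq1/2$. In the Boltzmann case let $\mu_\eps$ be the
restriction of $\mu$ to $[\eps,1]$, normalized to mass one. In the
Landau case let it be the unit point mass at $\eps$. Put
\[
Q^\eps(g,F)=\int Q_\tau(g,F)\,\mu_\eps(d\tau)=Q^+(g,F)-L(g)F,
\]
where the two terms correspond to those in \eqref{Qtau}. For $g\geq0$
the operator $Q^+(g,\cdot)$ preserves positivity. Moreover
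$\int Q^\eps(g,F)\,dv=0$ if $\jb vg$ and $\jb vF$ are integrable.

Fix a smooth convex function $\chi$ on $[0,\infty)$ with $\chi=1$ near
$0$ and $\chi(y)=y$ for $y\geq2$. Put $r_\eps=\eps\chi(r/\eps)$. Then
$\max(r,\eps)\leq r_\eps\leq1$, the Lipschitz constant does not
increase, and $r_\eps=r$ where $r\geq2\eps$. Define
$\rho_\eps,w_\eps,M_\eps$ by \eqref{data} and put
$f_0^\eps=(f_0/M)M_\eps$. Until we pass to the limit we omit the index
$\eps$ on $r,\rho,w,M,f_0$. Constants are independent of $\eps$ unless
stated otherwise.

Next we choose the parameters. For Theorem \ref{th1} let $N=1$ and
$\nu=0$. For Theorem \ref{th2} let $N$ be as given and fix
$2s<\nu<1$. Take $\Lambda_1\geq2\Lambda$ such that
\[
\Lambda^{-1}\int\big(\tfrac12-|v|^2\big)_+dv\geq\Lambda_1^{-1},
\qquad\text{and put}\quad c_1=\frac1{32\Lambda_1}.
\]
Fix $k\geq k_*(n,\Lambda_1)$ with $2k\geq q+N$ and
$4\Lambda\vartheta_k\leq c_1$. For $0\leq j\leq N$ set
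\begin{equation}\label{param}
\kappa=\frac{a-1}2,\qquad k_j=k+\frac{N-j}{1-\nu},\qquad
l_j=\frac a{2\kappa\gamma}\,(2k_j-n-\gamma-j)\geq1 .
\end{equation}
Let $\beta$ be the number $\beta_*$ given by Proposition \ref{prp1} for
$\Lambda_1,k_0,l_0$. Recalling that $\rho w^{-n}=w^{-n-\gamma}$, we
define
\[
\Phi_j=w^{-n-\gamma-j}\Big(1+\frac{|v|^2}{2k_jw^2}\Big)^{-k_j}
\Big(1+\frac{r^{2\kappa}|v|^2}{4l_0}\Big)^{-l_j},\qquad
\Phi=\Phi_0\,e^{-\beta|v|^2}.
\]
The choice of $l_j$ makes $\Phi_j$ almost independent of $x$ for
$|v|\gg r^{-\kappa}$. This is needed because, for $\gamma<1$, very fast
particles are not stopped. Finally, let $\K$ be the set of measurable
functions $g(t,x,v)$ such that
\[
\Lambda^{-1}w^{-n-\gamma}\Big(\frac12-\frac{|v|^2}{w^2}\Big)_+
\leq g\leq2\Lambda\Phi .
\]

At a fixed point $x$, consider the rescaling
$\widetilde F(v)=w^{n+\gamma}F(wv)$. It transforms $Q_\tau(g,F)$ into
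$Q_\tau(\widetilde g,\widetilde F)$, and the multiplier
$\rho|v|^\gamma$ into $|v|^\gamma$. The functions $\widetilde\Phi$ and
$\Psi_j=w^j\widetilde\Phi_j$ have the form \eqref{Psi}, with
$\eta=r^{2\kappa}w^2/(4l_0)$ and with Gaussian exponents $\beta w^2$
and $0$ respectively. They satisfy
\begin{equation}\label{order}
\begin{gathered}
e^{-|v|^2}\leq\widetilde\Phi\leq\Psi_0\leq\dots\leq\Psi_N,\qquad
e^{-3|v|^2/4}\leq\Psi_0,\\
\jb v^{2/(1-\nu)}\Psi_{j-1}\leq C\Psi_j .
\end{gathered}
\end{equation}
In particular $M\leq\Phi$ and $f_0\in\K$.

Let $1\leq i\leq j\leq N$, $|h|\leq\Phi_i$ and $|F|\leq B\Phi_{j-i}$.
After rescaling, Proposition \ref{prp2} with exponent $0$ gives
\begin{equation}\label{bil0}
|Q^\eps(h,F)|\leq
\big(CB\eps^{-2}+\vartheta_kB\rho|v|^\gamma\big)\Phi_j .
\end{equation}
In the setting of Theorem \ref{th2} we have
$\int\tau^{\nu-2}\mu_\eps(d\tau)\leq C$. So if in addition
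$|\nabla_vF|\leq B'\Phi_{j-i+1}$, the same proposition with exponent
$\nu$ gives
\begin{equation}\label{bil1}
|Q^\eps(h,F)|\leq
\big(C(B+B')+\vartheta_kB\rho|v|^\gamma\big)\Phi_j .
\end{equation}

The following lemma expresses the opacity of the gas near $S$.

\begin{lem}\label{barrier}
There is $C_1\geq1$ such that, for every $g\in\K$ and every
$W\in\{\Phi,\Phi_1,\dots,\Phi_N\}$,
\begin{equation}\label{super}
v\cdot\partial_xW-Q^\eps(g,W)\geq\big(c_1\rho|v|^\gamma-C_1\big)W
\quad\text{a.e.}
\end{equation}
Moreover, for $t\geq0$ the functions
\[
\overline f=\Lambda e^{C_1t}\Phi,\qquad
\underline f=\Lambda^{-1}w^{-n-\gamma}
\Big(1-C_1t-\frac{|v|^2}{w^2}\Big)_+
\]
satisfy $X_0\overline f\geq Q^\eps(g,\overline f)$ and
$X_0\underline f\leq Q^\eps(g,\underline f)$ a.e.
\end{lem}

\begin{proof}
By \eqref{order}, Proposition \ref{prp1} applies after rescaling, with
$\Lambda_1$ in place of $\Lambda$. It yields
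\begin{equation}\label{damp}
Q^\eps(g,W)\leq\big(C-2c_1\rho|v|^\gamma\big)W .
\end{equation}
The function $\Phi_j$ depends on $x$ only through $r$. By the choice of
$l_j$ in \eqref{param},
\[
r\,\partial_r\log\Phi_j=
\frac{2\kappa l_j}{1+r^{2\kappa}|v|^2/(4l_0)}
-\frac{2k_ja/\gamma}{1+|v|^2/(2k_jw^2)} .
\]
Since $r$ is Lipschitz and $r,w\leq1$, it follows that
\[
\frac{|v\cdot\partial_xW|}{W}\leq\frac{C|v|}{r\,(1+r^{2\kappa}|v|^2)}
\leq C_2\,r^{-1-\kappa}\min(1,|v|^\gamma).
\]
Now $r^{-1-\kappa}=r^\kappa\rho$. Where $C_2r^\kappa\leq c_1$, the right
side is therefore at most $c_1\rho|v|^\gamma$. Elsewhere $r$ is bounded
below, and the right side is bounded by a constant. With \eqref{damp},
this proves \eqref{super} for large $C_1$, and hence the inequality for
$\overline f$.

Let $F=(c-|v|^2)_+$ with $c\leq1$. If $F(v)>0$, then $|v|\leq1$ and
\[
J_\tau\,\E F(v+\xi\omega)\geq\E\big(c-|v+\xi\omega|^2\big)=F(v)-\xi^2 .
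\]
Hence
$Q_\tau(\widetilde g,F)(v)\geq-\int\widetilde g\,|v-u|^{2+\gamma}du\geq-C$.
Thus on the set $\{\underline f>0\}$ we have
$Q^\eps(g,\underline f)\geq-C\Lambda^{-1}w^{-n-\gamma}$. On this set
$|v|\leq w$, and $w$ is Lipschitz because $a/\gamma>1$. So
\[
X_0\underline f\leq(C-C_1)\Lambda^{-1}w^{-n-\gamma}
\]
there, with $C$ independent of $C_1$, and the inequality holds for
large $C_1$. Almost everywhere on $\{\underline f=0\}$ we have
$X_0\underline f=0\leq Q^\eps(g,\underline f)$.
\end{proof}

From now on $0<T\leq1/(2C_1)$. Then every function between
$\underline f$ and $\overline f$ on $[0,T]$ belongs to $\K$. Solutions
of the approximate equations are understood in the mild sense, that is,
they are absolutely continuous along almost every characteristic. For
$K>C_1$ and $1\leq j\leq N$ put
\[
\|h\|_j=\operatorname*{ess\,sup}_{[0,T]\times\T^n\times\R^n}
\frac{|h|}{e^{Kt}\Phi_j}.
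\]

\begin{lem}\label{linear}
Let $g\in\K$.

{\rm(i)} The problem $X_0f=Q^\eps(g,f)$, $f(0)=f_0$, has a solution on
$[0,T]$ with $\underline f\leq f\leq\overline f$.

{\rm(ii)} Suppose that $X_0h=Q^\eps(g,h)+G$, that $\|h\|_j<\infty$, and
that
\[
|h(0)|\leq H_0\Phi_j,\qquad
|G|\leq e^{Kt}\big(G_0+G_1\rho|v|^\gamma\big)\Phi_j
\]
with constants $H_0,G_0,G_1\geq0$. Then
\[
\|h\|_j\leq H_0+\frac{G_0}{K-C_1}+\frac{G_1}{c_1}.
\]
\end{lem}

\begin{proof}
(i) Note that $\underline f(0)\leq f_0\leq\overline f(0)$. Put
$F_0=\underline f$ and solve, along characteristics,
\[
X_0F_{i+1}+L(g)F_{i+1}=Q^+(g,F_i),\qquad F_{i+1}(0)=f_0 .
\]
Lemma \ref{barrier} and the positivity of $Q^+$ give, by induction,
$\underline f\leq F_i\leq F_{i+1}\leq\overline f$. The monotone limit
is the required solution.

(ii) Let $H$ be the asserted bound and put $W=He^{Kt}\Phi_j$. By
\eqref{super},
\[
X_0W\geq Q^\eps(g,W)+|G| .
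\]
Hence $y=(\pm h-W)_+$ satisfies $y(0)=0$ and
$X_0y\leq Q^+(g,y)-L(g)y$. All terms are integrable, since
$y\leq C_\eps\jb v^{-2k}$. The right side has integral zero in $v$.
Integrating in $(t,x,v)$, we get $y=0$.
\end{proof}

We can now solve the approximate nonlinear problem. Put $f^{(0)}=f_0$,
and let $f^{(m+1)}$ be the solution given by Lemma \ref{linear}(i) for
$g=f^{(m)}$. All these functions belong to $\K$.

\begin{prp}\label{prp3}
The sequence $f^{(m)}$ converges a.e. to a solution $f^\eps$ of
\[
X_0f^\eps=Q^\eps(f^\eps,f^\eps),\qquad f^\eps(0)=f_0,
\]
on $[0,T]$, and $\underline f\leq f^\eps\leq\overline f$.
\end{prp}

\begin{proof}
Let $h_m=f^{(m+1)}-f^{(m)}$. Then $\|h_m\|_1<\infty$, and for $m\geq1$
\[
X_0h_m=Q^\eps(f^{(m)},h_m)+Q^\eps(h_{m-1},f^{(m)}),\qquad h_m(0)=0 .
\]
Apply \eqref{bil0} with $i=j=1$ and $B=2\Lambda$, and then Lemma
\ref{linear}(ii). Since $4\Lambda\vartheta_k\leq c_1$, we obtain
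\[
\|h_m\|_1\leq\Big(\frac{C\eps^{-2}}{K-C_1}+\frac12\Big)\|h_{m-1}\|_1 .
\]
For $K$ large, depending on $\eps$, the factor is at most $3/4$. This
puts no restriction on $T$. So the sequence converges, and the limit
solves the equation by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Take $T=1/(2C_1)$. We restore the index $\eps$, so that $r,\rho,w$ are
again the functions in \eqref{data}, and we let $\eps\to0$ in three
steps.

\medskip\noindent{\bf\emph{Step 1.}} Claim: a subsequence of
$f^\eps(t)$ converges weakly in $L^1$ for every $t\in[0,T]$, and the
limit satisfies \eqref{main}.

From $f^\eps\leq2\Lambda\Phi$, $2k_0\geq q\geq n+5$ and
$\rho_\eps\leq\rho$, we get by rescaling
\begin{gather}
\int f^\eps\big(\jb v^4+|\log f^\eps|\big)\,dv\leq C\rho(1+\log\rho),
\label{mom}\\
\iint f^\eps f^\eps_*\big(|z|^{1+\gamma}+|z|^{2+\gamma}\big)\,dv\,dv_*
\leq C\rho_\eps^2w_\eps^{1+\gamma}=Cw_\eps^{1-\gamma}\leq C .
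\label{coll}
\end{gather}
For each $\delta>0$ we also have
\begin{equation}\label{loc}
f^\eps\leq C_\delta\,e^{-\beta|v|^2}\quad\text{on }\{r\geq\delta\}.
\end{equation}
The right sides of \eqref{mom} and \eqref{coll} are integrable on
$\T^n$, and $S$ has measure zero. So their integrals over
$\{r<\delta\}$ tend to $0$ with $\delta$. With \eqref{loc}, this shows
that the functions $f^\eps(t)$ lie in a weakly compact subset of $L^1$.

By \eqref{Abound} and \eqref{coll}, the functions
$t\mapsto\iint f^\eps\varphi\,dx\,dv$ are uniformly Lipschitz for each
$\varphi\in C_0^\infty$. By the Arzel\`a--Ascoli theorem, a subsequence
converges for every $t$ to a weakly continuous limit $f$, with
$f(0)=f_0$. Where $r\geq2\eps$ the barriers do not depend on $\eps$, so
they pass to the limit. This gives \eqref{main}, and $f$ also satisfies
\eqref{mom} and \eqref{coll}.

\medskip\noindent{\bf\emph{Step 2.}} Claim: $f$ is a weak solution.

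We use the averaging lemma of DiPerna and Lions \cite{DL1}: if $u_\eps$
is bounded in $L^2(\R^{2n+1})$ and $X_0u_\eps$ is bounded in
$L^2_{t,x}(H_v^{-m})$ for some $m\geq0$, then $\int u_\eps\phi(v)\,dv$
is relatively compact in $L^2_{loc}(\R^{n+1})$ for every
$\phi\in C_0^\infty(\R^n)$.

Let $\zeta(t,x)$ be a smooth cutoff function with small support in
$(0,T)\times(\T^n\setminus S)$. By \eqref{Abound}, \eqref{coll} and
\eqref{loc}, the lemma applies to $\zeta f^\eps$ with $m>2+n/2$. Hence
the velocity averages of $f^\eps$ converge strongly outside $S$.
Testing against products $\phi_1(v)\phi_2(v_*)$ and using \eqref{loc},
we deduce that
\begin{equation}\label{prod}
f^\eps f^\eps_*\rightharpoonup ff_*\quad\text{on }\{r\geq\delta\},
\end{equation}
weakly in $L^1$ with any polynomial weight in $(v,v_*)$.

The function $f^\eps$ satisfies \eqref{weak} with $A\varphi$ replaced
by $\int A_\tau\varphi\,\mu_\eps(d\tau)$. The latter converges
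pointwise to $A\varphi$ and obeys \eqref{Abound}. By \eqref{loc} and
\eqref{prod} we can pass to the limit on $\{r\geq\delta\}$. The
contribution of $\{r<\delta\}$ is uniformly small by \eqref{mom} and
\eqref{coll}. This proves \eqref{weak}.

\medskip\noindent{\bf\emph{Step 3.}} Claim: the conservation laws and
the entropy inequality hold.

For fixed $\eps$ we have $f^\eps\leq C_\eps e^{-\beta|v|^2}$ and
$L(f^\eps)\leq C_\eps\jb v^\gamma$. Dropping the gain term and using
$f_0^\eps\geq\Lambda^{-1}M_\eps$, we also obtain
$f^\eps\geq C_\eps^{-1}e^{-C_\eps|v|^2}$. So the classical computations
are justified. They show that $f^\eps$ satisfies the local conservation
laws, and that
\begin{equation}\label{Hthm}
\iint f^\eps(t)\log f^\eps(t)+\int_0^t\!\!\int D^\eps(f^\eps)\,dx\,dt'
=\iint f_0^\eps\log f_0^\eps,
\end{equation}
where $D^\eps\geq0$ is the entropy dissipation of $Q^\eps$.

The conservation laws involve moments of order at most three, and they
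pass to the limit by \eqref{mom}. The right side of \eqref{Hthm}
converges, by \eqref{mom} and because $f_0^\eps=f_0$ on
$\{r\geq2\eps\}$. The entropy is weakly lower semicontinuous on sets of
bounded mass and energy. This gives the entropy inequality.

In the Boltzmann case the dissipation is lower semicontinuous too, as
in \cite{DL2}. Indeed, it is the integral of the nonnegative convex
function $\frac14(X-Y)\log(X/Y)$ of $X=f'f'_*$ and $Y=ff_*$ against the
collision kernel. Both arguments converge weakly on $\{r\geq\delta\}$,
by \eqref{prod} and the pre-postcollisional change of variables.
Moreover $\mu_\eps\geq\mu$ on $[\delta,1]$ for $\eps\leq\delta$. We let
first $\eps\to0$ and then $\delta\to0$.
\end{proof}

For Theorem \ref{th2} we return to the approximate problem and again
omit the index $\eps$ on $r,\rho,w,M,f_0$. Let
$D=(\partial_x,\ \partial_v+t\partial_x)$. These vector fields generate
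the Galilean translations
\[
(x,v)\mapsto(x+x_0+tv_0,\ v+v_0).
\]
They commute with $X_0$ and obey Leibniz' rule with respect to
$Q^\eps$.

\begin{prp}\label{prp4}
Under the assumptions of Theorem \ref{th2}, there are
$A_1,\dots,A_N\geq1$ and $K\geq2C_1$, independent of $\eps$, such that
for $T=1/K$ and all $m\geq0$,
\begin{equation}\label{Em}
\|D^\alpha f^{(m)}\|_{|\alpha|}\leq A_{|\alpha|},\qquad
1\leq|\alpha|\leq N .
\end{equation}
\end{prp}

\begin{proof}
The bounds $|\partial^\alpha r|\leq C_\alpha r^{1-|\alpha|}$ are
preserved by the truncation, uniformly in $\eps$. Since $w\leq r$ and
$f_0$ is a constant multiple of $M$, \eqref{order} gives
\begin{equation}\label{init}
|\partial^\alpha_{x,v}f_0|\leq Cw^{-|\alpha|}\jb{v/w}^{2|\alpha|}M
\leq C\Phi_{|\alpha|},\qquad|\alpha|\leq N .
\end{equation}
So \eqref{Em} holds for $m=0$ if the $A_j$ are large.

Suppose that \eqref{Em} holds for $g=f^{(m)}$, and let $f=f^{(m+1)}$.
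Put $Y_j=\max_{|\alpha|=j}\|D^\alpha f\|_j$. We show that $Y_j\leq A_j$
by induction on $j$. So assume that $Y_i\leq A_i$ for $1\leq i<j$.

\medskip\noindent{\bf\emph{Step 1.}} Claim: $Y_j<\infty$.

For $|\alpha|=j-1$ we have
\begin{equation}\label{Leib}
X_0D^\alpha f=Q^\eps(g,D^\alpha f)+\sum_{0\neq\alpha'\leq\alpha}
\binom{\alpha}{\alpha'}Q^\eps(D^{\alpha'}g,D^{\alpha-\alpha'}f).
\end{equation}
Let $h$ be a difference quotient of $D^\alpha f$ along a small Galilean
translation. For fixed $\eps$ the functions $\log\Phi_i$ are globally
Lipschitz, so such a translation changes $\Phi_i$ by at most a factor
$2$. In particular $\|h\|_j<\infty$, and $|h(0)|\leq C\Phi_j$ by
\eqref{init}.

By \eqref{Leib}, $X_0h-Q^\eps(g,h)$ is a finite sum of terms
$Q^\eps(h',F)$. In each of them, for some $1\leq i\leq j$, the function
$h'$ carries $i$ derivatives or differences of $g$, and $F$ carries
$j-i$ derivatives or differences of $f$. Thus $|h'|\leq C\Phi_i$ and
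$|F|\leq C\Phi_{j-i}$, uniformly in the translation. Now \eqref{bil0}
and Lemma \ref{linear}(ii) bound $\|h\|_j$ by a constant which depends
on $\eps$ but not on the translation. This proves the claim, and
\eqref{Leib} then holds for $|\alpha|=j$.

\medskip\noindent{\bf\emph{Step 2.}} Claim: $Y_j\leq A_j$.

Let $|\alpha|=j$. We estimate the sum in \eqref{Leib} by \eqref{bil1},
using $t\leq1$ and $e^{Kt}\leq3$. Since $|f|\leq2\Lambda\Phi_0$ and
$4\Lambda\vartheta_k\leq c_1$,
\[
|Q^\eps(D^\alpha g,f)|\leq
A_je^{Kt}\Big(C(1+Y_1)+\frac{c_1}2\rho|v|^\gamma\Big)\Phi_j .
\]
The remaining terms are bounded by
$B_j(1+Y_j+\rho|v|^\gamma)\Phi_j$. Here $B_j\geq1$ may depend on
$A_1,\dots,A_{j-1}$, but not on $A_j,K,m$ or $\eps$. After enlarging
$B_j$, Lemma \ref{linear}(ii) and \eqref{init} give
\[
Y_j\leq B_j+\frac12A_j+\frac{B_jA_j}{K-C_1}\,(1+Y_j).
\]
We choose $A_j\geq8B_j$ successively for $j=1,\dots,N$, and then $K$ so
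large that $8B_jA_j\leq K-C_1$ for all $j$. Since $Y_j$ is finite, we
obtain $\frac78Y_j\leq\frac34A_j$. This closes both inductions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Take $T=1/K$. Letting $m\to\infty$ in \eqref{Em}, we get
\[
|\partial^\alpha_{x,v}f^\eps|\leq C\Phi_{|\alpha|},\qquad|\alpha|\leq N .
\]
Since $2k_j>n+\gamma+j$, we have $\Phi_j\leq C_\delta\jb v^{-2k}$ on the
set where $r\geq\delta$ or $|v|\geq\delta$, uniformly in $\eps$. These
bounds pass to the limit $f$ constructed in the proof of Theorem
\ref{th1}, which gives the first assertion.

For $x\notin S$, Proposition \ref{prp2} shows that the integral
$Q(f,f)=\int Q_\tau(f,f)\,\mu(d\tau)$ converges absolutely and is
locally bounded. By the equation, $f$ is locally Lipschitz in $t$
there. As $N\geq2$, interpolation shows that $\nabla_{x,v}f$ is
continuous. By dominated convergence $Q(f,f)$ is continuous as well,
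and hence so is $\partial_tf$.
\end{proof}

\end{document}
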